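\documentclass[a4paper,10pt]{amsart}
\usepackage[a4paper,tmargin=35mm,bmargin=32mm,hmargin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gld}{gld}
\DeclareMathOperator{\CM}{\mathsf{CM}}
\DeclareMathOperator{\sCM}{\underline{\mathsf{CM}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
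\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\op}{\mathrm{op}}

\title[Countable Cohen--Macaulay type for orders]{The countable Cohen--Macaulay type problem for two-dimensional orders and Gorenstein orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a result of second Brauer--Thrall type for noncommutative isolated singularities over a complete local ring with algebraically closed residue field, in equal or mixed characteristic. Every two-dimensional order of infinite Cohen--Macaulay type has infinitely many indecomposable maximal Cohen--Macaulay modules of the same multiplicity. The same holds for Gorenstein orders of any dimension, except possibly when the Betti numbers of the top tend to infinity at most linearly and its Yoneda algebra is noetherian on neither side. Over an uncountable residue field, none of the orders covered has countably infinite Cohen--Macaulay type.
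\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The second Brauer--Thrall conjecture predicts that infinite representation type is always witnessed by infinitely many modules of one size. For finite-dimensional algebras over an algebraically closed field it was established by Bautista \cite{Bau85} and Bongartz \cite{Bon85}, after work of Nazarova and Roiter. We state it in the following form.

\begin{theorem}\label{classical}
Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field $k$. The following conditions are equivalent:
\begin{enumerate}[label=(\arabic*), font=\normalfont]
\item $\Lambda$ is of finite representation type.
\item There are only finitely many indecomposable $\Lambda$-modules of each finite dimension, up to isomorphism.
\end{enumerate}
If $k$ is uncountable, these conditions hold as soon as there are only countably many finite-dimensional indecomposable $\Lambda$-modules, up to isomorphism.
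\end{theorem}

For maximal Cohen--Macaulay (CM) modules, the last assertion fails without a hypothesis on the singular locus: the hypersurfaces of types $A_\infty$ and $D_\infty$ have countably infinite CM type \cite{BGS87}. Huneke and Leuschke \cite{HL03} asked whether a complete CM local ring of countable CM type with an isolated singularity must have finite CM type. The question makes equal sense for orders. Hiramatsu and Yoshino \cite[\S 1]{HY26} recently met it in their study of Krull--Gabriel dimension, and they point out that it is open even for Gorenstein orders.

We answer this question for all orders of dimension two, and for all Gorenstein orders outside one narrow class. For an order $\Lambda$ over a complete local ring $R$, let $S$ be the direct sum of the simple right $\Lambda$-modules, one from each isomorphism class. Write $\beta_n$ for the length of the $R$-module $\Ext^n_\Lambda(S,S)$.

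\begin{theorem}\label{main}
Let $R$ be a complete CM local ring with algebraically closed residue field $k$, and let $\Lambda$ be an $R$-order with at most an isolated singularity. Assume one of the following:
\begin{enumerate}[label=(\alph*), font=\normalfont]
\item $\dim R=2$.
\item $\Lambda$ is Gorenstein and the algebra $\Ext^*_\Lambda(S,S)$ is left or right noetherian.
\item $\Lambda$ is Gorenstein and $\liminf_n\beta_n<\infty$.
\item $\Lambda$ is Gorenstein and $\limsup_n\beta_n/n=\infty$.
\end{enumerate}
Then the following conditions are equivalent:
\begin{enumerate}[label=(\arabic*), font=\normalfont]
\item $\Lambda$ is of finite CM type.
\item There are only finitely many indecomposable maximal CM $\Lambda$-modules of each multiplicity, up to isomorphism.
\end{enumerate}
If $k$ is uncountable, they are also equivalent to:
\begin{enumerate}[label=(\arabic*), font=\normalfont, start=3]
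\item There are only countably many indecomposable maximal CM $\Lambda$-modules, up to isomorphism.
\end{enumerate}
\end{theorem}

The ring $R$ need not contain a field, and there is no restriction on the characteristic of $k$ or on the ramification of $\Lambda$. A commutative Gorenstein local ring always satisfies (b) or (d), so the theorem has the following special case.

\begin{corollary}\label{commutative}
Let $R$ be a complete CM local ring with algebraically closed residue field and at most an isolated singularity. If $R$ is Gorenstein or two-dimensional, then the conclusion of Theorem~\ref{main} holds for $\Lambda=R$.
\end{corollary}

We now describe the closest earlier results. For equicharacteristic hypersurfaces, the problem is governed by the theory of simple singularities of Buchweitz, Greuel and Schreyer \cite{BGS87} and Kn\"orrer \cite{Kno87}. Dieterich \cite{Die87} proved the second Brauer--Thrall statement for isolated hypersurface singularities over algebraically closed fields of characteristic different from two. Results for one-dimensional commutative rings are surveyed in \cite{LW13}, and Stone \cite{Sto14} treats graded cases of the question of Huneke and Leuschke. Two-dimensional orders of finite type over a field were studied by Reiten and Van den Bergh \cite{RV89}. Our proof uses neither a classification of singularities nor Theorem~\ref{classical}, and this is why it applies to noncommutative orders and in mixed characteristic.

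Here is a sketch of the implication (2)$\Rightarrow$(1). Under (2), a periodic module in an infinite Auslander--Reiten component lies in a tube, by the argument of Happel, Preiser and Ringel \cite{HPR80}. An inverse limit along the tube gives a finitely generated $\Lambda[[t]]$-module. For Artin algebras, such limits are a known source of generic modules; see Krause \cite{Kra98}. We specialize the generic fibre of this module to $k$, and test the result against a functor that vanishes on all maximal CM modules of small multiplicity. This rules out the tube (Proposition~\ref{no-tube}).

It remains to find a periodic module. In dimension two, the Auslander--Reiten translation preserves multiplicity, so every module is periodic. For a Gorenstein order of any other dimension, a count of parameters shows that $\beta_n=O(n)$ (Proposition~\ref{growth}). This is analogous to the bound on the complexity of tame blocks in \cite{Far07}. Each of (b) and (c) then supplies a periodic module.

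\begin{remark}
Theorem~\ref{main} does not settle the question for all orders. In dimensions other than two, it says nothing about non-Gorenstein orders. It also leaves out Gorenstein orders for which $\beta_n\to\infty$, $\beta_n=O(n)$, and the Yoneda algebra is noetherian on neither side. Moreover, the second Brauer--Thrall conjecture is often stated with infinitely many multiplicities, each attained by infinitely many indecomposables. For algebras this follows from the existence of one such multiplicity by a theorem of Smal\o\ \cite{Sma80}. We only prove the existence of one.
\end{remark}

\section{Preliminaries}

Throughout, $(R,\mm,k)$ is a complete CM local ring of dimension $d$, with $k$ algebraically closed and canonical module $\omega_R$. Length over $R$ is denoted by $\ell$ and Matlis duality by $(-)^\vee$. We fix an $R$-order $\Lambda$, that is, a nonzero module-finite $R$-algebra which is maximal CM over $R$. We always assume that $\Lambda$ has \emph{at most an isolated singularity}: $\gld\Lambda_\pp=\dim R_\pp$ for each prime $\pp\ne\mm$ in its support. Modules are right modules unless stated otherwise, and are counted up to isomorphism.

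\subsection{Maximal Cohen--Macaulay modules and multiplicity}

Let $\CM\Lambda$ be the category of finitely generated $\Lambda$-modules that are maximal CM over $R$, including zero. It is a Krull--Schmidt exact category, and $(-)^\dagger=\Hom_R(-,\omega_R)$ is an exact duality between $\CM\Lambda$ and $\CM\Lambda^\op$. By an \emph{injective} we mean an injective object of $\CM\Lambda$; these are the modules $P^\dagger$ with $P$ finitely generated projective over $\Lambda^\op$.

Every $M\in\CM\Lambda$ is projective on the punctured spectrum. Hence its endomorphism rings modulo projectives and modulo injectives have finite length. In particular, some system of parameters of $R$ annihilates the functor $\Ext^1_\Lambda(M,-)$ on all $\Lambda$-modules.

Fix a system of parameters $\bz=z_1,\dots,z_d$. Let $e(M)$ be the multiplicity of a finitely generated module $M$ with respect to $\bz$, which is zero when $\dim M<d$. It is additive on exact sequences. The module $M$ is maximal CM if and only if $e(M)=\ell(M/\bz M)$, and in that case $e(M^\dagger)=e(M)$; see \cite[\S\S 3.3, 4.7]{BH98}. We call $\Lambda$ \emph{CM-discrete} if it satisfies condition (2) of Theorem~\ref{main}. Equivalently, for each $c$ there are only finitely many $M\in\CM\Lambda$ with $e(M)\le c$.

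Let $K$ be a finitely generated $\Lambda^\op$-module. Its minimal syzygy $\Omega^jK$ can be generated by $\ell\Ext^j_{\Lambda^\op}(K,S^\vee)$ elements, so
\begin{equation}\label{betti}
e(\Omega^jK)\le e(\Lambda)\,\ell\Ext^j_{\Lambda^\op}(K,S^\vee)\qquad(j\ge0).
\end{equation}
Furthermore, the duality $\mathrm{R}\!\Hom_R(-,\omega_R)$ sends a module $N$ of finite length to $N^\vee[-d]$. Thus
\begin{equation}\label{duality}
\Ext^{d+j}_\Lambda(N,M)\cong\Ext^j_{\Lambda^\op}(M^\dagger,N^\vee)\qquad(M\in\CM\Lambda).
\end{equation}
We need a bound on the size of the maximal CM approximations of Auslander and Buchweitz \cite{AB89}.

\begin{lemma}\label{approx}
Let $N$ be a $\Lambda$-module of finite length. There is $Z\in\CM\Lambda$ such that $e(Z)\le e(\Lambda)\,\ell\Ext^d_\Lambda(S,N)$ and $\Ext^1_\Lambda(-,Z)\cong\Ext^1_\Lambda(-,N)$ as functors on $\CM\Lambda$.
\end{lemma}

\begin{proof}
Let $P_\bullet$ be a minimal projective resolution of $N^\vee$, and put $Z=(\Omega^dN^\vee)^\dagger$. Dualizing the truncated resolution gives an exact sequence
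\[0\to P_0^\dagger\to\dots\to P_{d-1}^\dagger\to Z\to N\to0.\]
The functors $\Ext^{>0}_\Lambda(-,P_i^\dagger)$ vanish on $\CM\Lambda$, which gives the isomorphism. The inequality follows from \eqref{betti} and Matlis duality.
\end{proof}

\subsection{Auslander--Reiten sequences and defects}

Each indecomposable non-projective $Z\in\CM\Lambda$ is the last term of an Auslander--Reiten (AR) sequence in $\CM\Lambda$, and each indecomposable non-injective module is the first term of one. The first term $\tau Z$ of the sequence ending in $Z$ is $(\Omega^d\Tr Z)^\dagger$, up to injective summands. See \cite{Aus78,AR87}; the passage from a Gorenstein to a CM base ring is explained in \cite[\S 2.8]{Nak22}.

For an exact sequence $\eta\colon 0\to A\to B\to C\to0$ in $\CM\Lambda$ and any $\Lambda$-module $N$, set
\begin{align*}
F_\eta(N)&=\Coker\bigl(\Hom_\Lambda(B,N)\to\Hom_\Lambda(A,N)\bigr)\\
&\cong\Ker\bigl(\Ext^1_\Lambda(C,N)\to\Ext^1_\Lambda(B,N)\bigr).
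\end{align*}
The next lemma is a functorial form of the principle that almost split morphisms give isolated points of the Ziegler spectrum; compare Laking's appendix to \cite{Nak22}.

\begin{lemma}\label{remove}
Let $W\in\CM\Lambda$, and let $\cL$ be a finite set of indecomposables in $\CM\Lambda$. There is an exact sequence $\eta$ in $\CM\Lambda$ such that $F_\eta(Z)=0$ for $Z\in\cL$, and $\ell F_\eta(Z)=\ell\Ext^1_\Lambda(W,Z)$ for every other indecomposable $Z\in\CM\Lambda$.
\end{lemma}

\begin{proof}
The category $\CM\Lambda$ has weak kernels, given by maximal CM approximations of kernels. By duality it has weak cokernels. Therefore the finitely presented covariant functors on $\CM\Lambda$ are closed under kernels, images and cokernels.

Start with $T=\Ext^1_\Lambda(W,-)$. It is finitely presented, vanishes on injectives, and has values of finite length. Suppose that $T(Z)\ne0$ for some $Z\in\cL$, and let $T'$ be the image of a nonzero morphism $\Hom_\Lambda(Z,-)\to T$. Then $T'$ maps onto the simple functor $\Hom_\Lambda(Z,-)/\rad(Z,-)$. The latter is finitely presented, because $Z$ is not injective and so begins an AR-sequence. Let $T''$ be the kernel of this surjection. Replacing $T$ by $T''\oplus T/T'$ lowers $\ell T(Z)$ and preserves the length at every other indecomposable.

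After finitely many steps we obtain a finitely presented functor $F$ with the required lengths. Let $A\to B$ be a morphism presenting it. As $F(\Lambda^\dagger)=0$, the map $B^\dagger\to A^\dagger$ is surjective. Hence $A\to B$ is injective with maximal CM cokernel, and $F=F_\eta$ for the resulting sequence $\eta$.
\end{proof}

\subsection{Gorenstein orders}\label{gorenstein}

In this subsection $\Lambda$ is \emph{Gorenstein}, meaning that $\Lambda^\dagger$ is a projective $\Lambda$-module. We recall some standard facts; see \cite{Aus78,Buc21,Iya18}. The category $\CM\Lambda$ is Frobenius. Its stable category $\cT=\sCM\Lambda$, with suspension $\Sigma$, is equivalent to the singularity category of $\Lambda$. The functor $\nu=-\otimes_\Lambda\Lambda^\dagger$ is an $R$-linear autoequivalence of the module category. On $\cT$, the functor $\nu\Sigma^{d-1}$ is a Serre functor and $\tau=\nu\Sigma^{d-2}$.

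Put
\[G=\Omega^dS,\qquad h(X,Y)=\ell\Hom_\cT(X,Y),\qquad \lambda(Y)=h(G,Y).\]
Since $\nu$ permutes the simple modules, we have $\nu G\cong G$. Consequently
\begin{equation}\label{serre}
\lambda(\nu Y)=\lambda(Y)\qquad\text{and}\qquad h(Y,\Sigma^nG)=\lambda(\Sigma^{d-1-n}Y).
\end{equation}
The canonical ring homomorphism $\Ext^*_\Lambda(S,S)\to\bigoplus_n\Hom_\cT(G,\Sigma^nG)$ is bijective in degrees greater than $d$.

Nakamura \cite[Proposition 3.3]{Nak22} showed that $\lambda(Y)>0$ for every nonzero $Y\in\cT$. We use a quantitative version of this fact.

\begin{lemma}\label{test}
Every $Y\in\cT$ is isomorphic in $\cT$ to a module of multiplicity at most $e(\Lambda)\lambda(Y)$. If $\Lambda$ is CM-discrete, there are therefore only finitely many objects with a given value of $\lambda$.
\end{lemma}

\begin{proof}
Write $Y\cong\Sigma Z$. Then $Y\cong(\Omega(Z^\dagger))^\dagger$ in $\cT$, and \eqref{duality} gives
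\[\lambda(Y)=\ell\Ext^{d+1}_\Lambda(S,Z)=\ell\Ext^1_{\Lambda^\op}(Z^\dagger,S^\vee).\]
Now apply \eqref{betti}.
\end{proof}

\subsection{Orders of dimension two}

In dimension two, the fundamental sequences of \cite{Aus86,RV89} extend $\tau$ to the projective modules. We include their construction in our generality.

\begin{lemma}\label{dim-two}
Assume that $d=2$.
\begin{enumerate}[label=(\arabic*), font=\normalfont]
\item The translation $\tau$ extends to a permutation of all indecomposables in $\CM\Lambda$. For each indecomposable $Z$ there is an exact sequence $0\to\tau Z\to\theta Z\to Z$ in $\CM\Lambda$ whose maps are minimal left and minimal right almost split, respectively. The cokernel of the last map is simple if $Z$ is projective, and zero otherwise.
\item We have $e(\tau Z)=e(Z)$ and $e(\theta Z)=2e(Z)$.
\item There is $W\in\CM\Lambda$ such that $e(X)\le e(\Lambda)\,\ell\Ext^1_\Lambda(W,X)$ for every indecomposable non-injective $X\in\CM\Lambda$.
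\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $Z^*=\Hom_\Lambda(Z,\Lambda)$. The map $Z\to Z^{**}$ is bijective on the punctured spectrum and both modules have depth two, so it is bijective. Hence, if $Z$ is indecomposable and non-projective, so is $Z^*$, and $\tau Z=(Z^*)^\dagger$. For such $Z$ we take the AR-sequence.

Let $P$ be indecomposable projective with top $L$, and define $\tau P=(P^*)^\dagger$. This gives a bijection from indecomposable projectives to indecomposable injectives. The top of $P^*$ is $L^\vee$. By \eqref{duality}, the surjection $P^*\to L^\vee$ determines a class in $\Ext^2_\Lambda(L,\tau P)$, and thus an extension
\begin{equation}\label{fundamental}
0\to\tau P\to\theta P\to\rad P\to0.
\end{equation}
Apply $\Hom_R(-,\omega_R)$. The connecting map $P^*\to\Ext^1_R(\rad P,\omega_R)=L^\vee$ is the chosen surjection, and $\Ext^2_R(\rad P,\omega_R)=0$. It follows that $\theta P$ is maximal CM and that there is an exact sequence
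\[0\to P^\dagger\to(\theta P)^\dagger\to\rad P^*\to0.\]
Neither sequence splits, since $\rad P$ and $\rad P^*$ have depth one. Their first terms are indecomposable injectives. Therefore $\theta P\to P$ and $(\theta P)^\dagger\to P^*$ are minimal right almost split, which proves (1).

(2) At a minimal prime $\pp$ the algebra $\Lambda_\pp$ is semisimple or zero, so $Z_\pp$ and $Z^*_\pp$ have equal length over $R_\pp$. The associativity formula for multiplicities gives $e(\tau Z)=e(Z^*)=e(Z)$. The second equality follows by additivity.

(3) Let $W$ be the direct sum of the modules $\theta P$. Every morphism $\tau P\to X$ extends to $\theta P$. Thus \eqref{fundamental} embeds $\Ext^2_\Lambda(L,X)=\Ext^1_\Lambda(\rad P,X)$ into $\Ext^1_\Lambda(\theta P,X)$. Summing over $P$ and using \eqref{duality}, we get $\ell\Hom_{\Lambda^\op}(X^\dagger,S^\vee)\le\ell\Ext^1_\Lambda(W,X)$. Now use \eqref{betti} with $j=0$.
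\end{proof}

\subsection{Graded algebras with linearly bounded Hilbert function}

Call a graded $R$-module $M=\bigoplus_{i\ge0}M_i$ \emph{thin} if $\sum_{i\le n}\ell M_i=O(n)$. We use the graded Goldie theorem of Goodearl and Stafford \cite{GS00} in the following form: in a left noetherian, graded-prime, $\mathbb Z$-graded ring, every nonzero homogeneous ideal contains a homogeneous non-zero-divisor.

\begin{lemma}\label{thin}
Let $E=\bigoplus_{n\ge0}E_n$ be a left noetherian graded $R$-algebra whose components have finite length, with $\ell E_n=O(n)$. There are $m>0$ and $f\in E_m$ such that left multiplication by $f$ on $E$ has thin kernel and thin cokernel.
\end{lemma}

\begin{proof}
By noetherian induction, some finite product of graded-prime ideals is zero. Replacing factors by smaller ones from the same list, we may assume that the distinct factors $P_1,\dots,P_q$ are incomparable. Write $E_+=\bigoplus_{n>0}E_n$.

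If $E_+\not\subseteq P_i$, then $E_+\prod_{j\ne i}P_j$ has nonzero image in $E/P_i$. It therefore contains a homogeneous element $f_i$ which is a non-zero-divisor modulo $P_i$. After taking powers, these elements have the same degree $m>0$. Let $f$ be their sum; if there are none, take $f=0$ and $m=1$.

Let $B=E/P_i$. Either $B$ has finite length or $\ell(B/fB)_n=\ell B_n-\ell B_{n-m}$. In both cases $B/fB$ is thin. If $M$ is a finitely generated graded left $B$-module, then $M/fM$ is, as a graded $R$-module, a quotient of a finite sum of shifts of $B/fB$. So it is thin too. The partial products of our graded-prime ideals filter $E$ by finitely many such modules $M$. Hence $E/fE$ is thin. Finally,
\[\ell\Ker(f\colon E_n\to E_{n+m})=\ell E_n-\ell E_{n+m}+\ell(E/fE)_{n+m},\]
and summing over $n$ shows that the kernel is thin.
\end{proof}

\section{Proof of the main theorem}

Our first lemma restricts the formal one-parameter families over a CM-discrete order.

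\begin{lemma}\label{formal}
Assume that $\Lambda$ is CM-discrete. Let $\widehat X$ be a finitely generated $\Lambda[[t]]$-module on which $t$ acts injectively. For $n\ge1$, let $X_n\in\CM\Lambda$ contain $\widehat X/t^n\widehat X$ as a $\Lambda$-submodule, with colength bounded independently of $n$. Assume that each indecomposable non-injective module is a summand of only finitely many $X_n$. Then $\ell\Ext^1_\Lambda(W,X_n)$ is bounded for every $W\in\CM\Lambda$.
\end{lemma}

\begin{proof}
Set
\[s=\sum_{j=0}^d\binom dj\,\ell\Ext^{d+j}_\Lambda(S,\widehat X/t\widehat X).\]
The module $\widehat X/t^n\widehat X$ is filtered by $n$ copies of $\widehat X/t\widehat X$. For \emph{every} system of parameters $\bx$, the long exact sequences of $\Ext$ therefore give
\begin{equation}\label{slope}
\ell\Ext^d_\Lambda(S,X_n/\bx X_n)\le\sum_{j=0}^d\binom dj\,\ell\Ext^{d+j}_\Lambda(S,X_n)\le ns+O(1).
\end{equation}

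Let $\cL$ be the finite set of indecomposables of multiplicity at most $e(\Lambda)s$. Choose $\eta\colon0\to A\to B\to C\to0$ as in Lemma~\ref{remove}. Both $F_\eta$ and $\Ext^1_\Lambda(W,-)$ vanish on injectives, so $\ell F_\eta(X_n)=\ell\Ext^1_\Lambda(W,X_n)$ for large $n$.

Now choose $\bx$ annihilating $\Ext^1_\Lambda(C,-)$. Dividing by one parameter at a time, we see that $\Ext^1_\Lambda(C,X_n)\to\Ext^1_\Lambda(C,X_n/\bx X_n)$ is injective. Hence so is $F_\eta(X_n)\to F_\eta(X_n/\bx X_n)$, and
\begin{equation}\label{compare}
\ell\Ext^1_\Lambda(W,X_n)\le\ell F_\eta(X_n/\bx X_n)\qquad(n\gg0).
\end{equation}

On modules of finite length, both $\ell F_\eta(-)$ and $\ell\Ext^d_\Lambda(S,-)$ are integer linear combinations of finitely many functions $\ell\Hom_\Lambda(M,-)$ with $M$ finitely generated. Put $\widehat N=\widehat X/\bx\widehat X$. The maps $\widehat N/t^n\widehat N\to X_n/\bx X_n$ have kernels and cokernels of bounded length, so they change each of these functions by a bounded amount. By Proposition~\ref{specialize}, there is a $\Lambda$-module $N$ of finite length with
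\begin{align*}
\ell\Ext^d_\Lambda(S,X_n/\bx X_n)&=n\,\ell\Ext^d_\Lambda(S,N)+O(1),\\
\ell F_\eta(X_n/\bx X_n)&=n\,\ell F_\eta(N)+O(1).
\end{align*}
The first formula and \eqref{slope} show that $\ell\Ext^d_\Lambda(S,N)\le s$. Thus all indecomposable summands of the module $Z$ attached to $N$ by Lemma~\ref{approx} belong to $\cL$. It follows that $F_\eta(N)\cong F_\eta(Z)=0$. The second formula and \eqref{compare} finish the proof.
\end{proof}

We next treat two situations together. Assume that $\Lambda$ is CM-discrete and that one of the following holds:
\begin{enumerate}[label=(\Roman*)]
\item $d=2$, $\cC=\CM\Lambda$ and $\lambda=e$, with $\tau$ and $\theta$ as in Lemma~\ref{dim-two}.
\item $\Lambda$ is Gorenstein, $\cC=\cT$, $\lambda$ is as in \S\ref{gorenstein}, and $\tau Z\to\theta Z\to Z\to\Sigma\tau Z$ denotes the AR-triangle ending in $Z$.
\end{enumerate}
In both situations $\lambda$ is positive on indecomposables, takes each value on finitely many of them, and satisfies $\lambda(\theta Z)\le\lambda(Z)+\lambda(\tau Z)$. A \emph{component} of $\cC$ is a connected component of the graph of irreducible morphisms between indecomposables. The following lemma is a case of \cite{HPR80}. We give a short proof which also excludes loops.

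\begin{lemma}\label{tube}
In situation \textup{(I)} or \textup{(II)}, let $\Gamma$ be an infinite component containing a $\tau$-periodic object. There is $r\ge1$ such that the objects of $\Gamma$ can be labelled $[a,b]$, for integers $a<b$, subject only to the identifications $[a,b]=[a+r,b+r]$, in such a way that
\[\tau[a+1,b+1]=[a,b],\qquad\theta[a+1,b+1]=[a,b+1]\oplus[a+1,b].\]
Here $[a,a]$ denotes zero.
\end{lemma}

\begin{proof}
Let $\mu(Y,Z)$ be the dimension over $k$ of $\rad(Y,Z)/\rad^2(Y,Z)$. Since $k$ is algebraically closed, the multiplicity of $Y$ in $\theta Z$ equals both $\mu(Y,Z)$ and $\mu(\tau Z,Y)$. Thus $\tau$ is an automorphism of the locally finite graph $\Gamma$. A power of $\tau$ that fixes a vertex permutes its neighbours, so every vertex is periodic.

For $\tau$-orbits $U,V$ in $\Gamma$, let $c_{UV}$ be the number of indecomposable summands of $\theta Z$ lying in $V$, where $Z\in U$. Let $\lambda(U)$ be the average of $\lambda$ on $U$. Then
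\[|U|\,c_{UV}=|V|\,c_{VU}\qquad\text{and}\qquad\sum_Vc_{UV}\lambda(V)\le2\lambda(U).\]
Each orbit $U$ begins an infinite path $U=U_1,U_2,\dots$ of distinct adjacent orbits. The sequence $\lambda(U_i)$ is concave and tends to infinity, so it is strictly increasing.

Remove one copy of $\lambda(U_2)$ from the sum above. What remains is less than $\lambda(U)$. On the other hand, $c_{UV}>0$ implies $\lambda(V)\ge\lambda(U)/2$. So at most one term remains, counted with multiplicity, and it is less than $\lambda(U)$. Hence each orbit has exactly one higher neighbour, at most one lower neighbour, and no others, and all nonzero $c_{UV}$ equal $1$.

As $\lambda$ attains a minimum, the orbits form a half-line, and they all have the same size $r$. Label the lowest orbit by the symbols $[a,a+1]$, compatibly with $\tau$. Inductively define $[a,b+1]$ to be the higher summand of $\theta[a+1,b+1]$. The equality $\mu(Y,Z)=\mu(\tau Z,Y)$ identifies the lower summand as $[a+1,b]$.
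\end{proof}

\begin{proposition}\label{no-tube}
In situation \textup{(I)} or \textup{(II)}, no infinite component contains a $\tau$-periodic object.
\end{proposition}

\begin{proof}
Suppose that there is such a component, labelled as in Lemma~\ref{tube}. Call $b-a$ the \emph{level} of $[a,b]$.

\emph{Step 1.} We construct modules $M[a,b]\in\CM\Lambda$ representing $[a,b]$, with $M[a,a]=0$, and homomorphisms
\[\iota\colon M[a,b]\to M[a,b+1],\qquad\pi\colon M[a,b]\to M[a+1,b].\]
These data will be invariant under $(a,b)\mapsto(a+r,b+r)$. Moreover, for $a<b$ the sequence
\begin{equation}\label{mesh}
0\to M[a,b]\xrightarrow{\binom{\iota}{\pi}}M[a,b+1]\oplus M[a+1,b]\xrightarrow{(\pi\ \ -\iota)}M[a+1,b+1]
\end{equation}
will be exact. In (I) it will be a sequence as in Lemma~\ref{dim-two}(1). In (II) it will be a short exact sequence inducing an AR-triangle, and each $\iota$ will be injective with maximal CM cokernel. In (II) the modules are allowed to have projective summands.

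Choose any representatives at level one. Suppose that the modules and maps are given up to level $l$, and that \eqref{mesh} has the stated properties whenever $b-a<l$. Fix $a$ modulo $r$, put $b=a+l$, and write
\[A=M[a,b],\qquad B=M[a+1,b],\qquad C=M[a+1,b+1].\]

We claim that, in $\cC$, every morphism $A\to M[a+1,j]$ with $a+1\le j\le b$ factors through $\pi\colon M[a,j]\to M[a+1,j]$. This is clear for $j=a+1$. For larger $j$, the morphism is not invertible, because the levels differ. So it has the form $\pi g+\iota g'$ with $g'\colon A\to M[a+1,j-1]$. Induction on $j$ and the relation $\iota\pi=\pi\iota$ prove the claim.

Complete $-\iota\colon B\to C$, which is irreducible in $\cC$ unless $B=0$, to a minimal right almost split morphism $Y\oplus B\to C$ in $\cC$. Its kernel in (I), or its fibre in (II), is a minimal left almost split morphism $A\to Y\oplus B$. Let $\pi'$ be the second component. If $B\ne0$, the claim gives $\pi'=\pi u$ for some $u\in\End_\cC(A)$. Since $\pi'$ is irreducible, $u$ is invertible. After composing with $u^{-1}$, we may assume that $\pi'=\pi$. In (I) this completes the inductive step, with $M[a,b+1]=Y$.

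In (II), let $Q=C/\iota B$, and let $\varepsilon\in\Ext^1_\Lambda(Q,B)$ be the class of $0\to B\to C\to Q\to0$. The square formed by $A,Y,B,C$ is homotopy cartesian in $\cT$. It therefore extends to a morphism from a triangle on $A\to Y$ to a triangle on $B\to C$ which is invertible on the cones \cite[Lemma 1.4.4]{Nee01}. Consequently $\varepsilon=\pi_*\varepsilon'$ for an extension
\[\varepsilon'\colon\quad0\to A\to M\to Q\to0\]
in which $A\to M$ is isomorphic in $\cT$ to $A\to Y$, as an object under $A$. The equality $\varepsilon=\pi_*\varepsilon'$ gives a pushout square of modules, and hence a short exact sequence $0\to A\to M\oplus B\to C\to0$ with the prescribed components $\pi$ and $-\iota$. Its first map is minimal left almost split in $\cT$, so it induces an AR-triangle. We take $M[a,b+1]=M$.

\emph{Step 2.} We claim that for $a\le b\le c$ the composites of the maps $\iota$ and of the maps $\pi$ form an exact sequence
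\begin{equation}\label{rectangle}
0\to M[a,b]\to M[a,c]\to M[b,c]
\end{equation}
whose final cokernel has length bounded independently of $a,b,c$.

Indeed, \eqref{rectangle} is the total complex of a commutative rectangle whose fourth corner is $M[b,b]=0$. This rectangle is pasted from the squares \eqref{mesh} ending in $M[i,j]$ with $a<i\le b<j\le c$. In the derived category, the total complex of a pasted square is an extension of the total complexes of its two pieces. So \eqref{rectangle} is exact, and its cokernel is filtered by the cokernels of these squares. In (II) they all vanish. In (I) they vanish unless $M[i,j]$ is projective, in which case they are simple. Only finitely many levels contain a projective, and at most $l$ of our pairs $(i,j)$ have level $l$. This proves the claim.

\emph{Step 3.} Put $X_n=M[-nr,0]$, and let $\widehat X=\varprojlim X_n$ along the maps $\pi^r$. The maps
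\[X_n=M[-(n+1)r,-r]\xrightarrow{\ \iota^r\ }X_{n+1}\]
commute with the transition maps, and define an endomorphism $t$ of $\widehat X$. By \eqref{rectangle} there are exact sequences $0\to X_j\to X_{n+j}\to X_n$. Passing to the limit over $j$ gives an exact sequence
\[0\to\widehat X\xrightarrow{\ t^n\ }\widehat X\to X_n.\]
The images of the maps $X_{n+j}\to X_n$ have uniformly bounded colength. Hence the inverse system is Mittag-Leffler, and the image of $\widehat X$ in $X_n$ has bounded colength too.

The endomorphism $t$ is the limit of the endomorphisms $\pi^r\iota^r$ of the modules $X_n$, which are nilpotent by \eqref{rectangle}. Thus $\widehat X$ is a $\Lambda[[t]]$-module. It is $t$-adically separated, and $\widehat X/t\widehat X\subseteq X_1$ is finitely generated over $R$. So $\widehat X$ is finitely generated over $R[[t]]$ by \cite[Theorem 8.4]{Mat89}.

The $X_n$ are pairwise non-isomorphic indecomposables in $\cC$. Lemma~\ref{formal} therefore shows that $\ell\Ext^1_\Lambda(W,X_n)$ is bounded for every $W\in\CM\Lambda$. But $\lambda(X_n)\to\infty$. In (I) this contradicts Lemma~\ref{dim-two}(3). In (II) it contradicts the equality $\lambda(X_n)=\ell\Ext^1_\Lambda(\Sigma G,X_n)$.
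\end{proof}

We now bound the growth of the numbers $\beta_n$.

\begin{proposition}\label{growth}
Let $\Lambda$ be Gorenstein and CM-discrete. For all $A,Y\in\cT$,
\[\bigl|\,h(A,Y)-h(Y,\Sigma A)\,\bigr|\le h(A,A)+h(Y,Y).\]
If $d\ne2$, then $\beta_n=O(n)$.
\end{proposition}

\begin{proof}
Regard each morphism group as an affine space over $k$, as in \S\ref{coordinates}; its dimension is its length. The cone $E$ of any $\xi\colon A\to Y$ satisfies $\lambda(E)\le\lambda(Y)+\lambda(\Sigma A)$. By Lemma~\ref{test}, only finitely many cones occur.

For each such $E$, let $U_E$ be the set of $g\in\Hom_\cT(Y,E)$ for which $\{\xi\colon A\to Y\mid g\xi=0\}$ has length at most $h(A,A)$. This set is constructible, and so is
\[I_E=\{(g,\xi)\in U_E\times\Hom_\cT(A,Y)\mid g\xi=0\}.\]
Projection to $U_E$ shows that
\[\dim I_E\le h(Y,E)+h(A,A)\le h(Y,Y)+h(Y,\Sigma A)+h(A,A).\]
If $A\xrightarrow{\xi}Y\xrightarrow{g}E\to\Sigma A$ is a triangle, the morphisms $A\to Y$ killed by $g$ form the module $\xi\End_\cT(A)$. Hence $(g,\xi)\in I_E$. The images of the finitely many sets $I_E$ therefore cover $\Hom_\cT(A,Y)$, and
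\[h(A,Y)\le h(Y,\Sigma A)+h(A,A)+h(Y,Y).\]
The same inequality for the pair $(Y,\Sigma A)$ gives the opposite estimate.

Take $A=G$ and $Y=\Sigma^nG$. By \eqref{serre} we have $h(Y,\Sigma A)=\lambda(\Sigma^{n+d-2}G)$. Thus $|\beta_n-\beta_{n+d-2}|\le2h(G,G)$ for all large $n$. If $d\ne2$, this gives $\beta_n=O(n)$.
\end{proof}

The last ingredient holds for every order with at most an isolated singularity. It combines compactness with Maranda's lifting argument; for the latter, compare \cite[Chapter 6]{Yos90}.

\begin{lemma}\label{countable}
If $k$ is uncountable and $\CM\Lambda$ has only countably many indecomposables, then $\Lambda$ is CM-discrete.
\end{lemma}

\begin{proof}
Fix $c\ge1$. A module $M\in\CM\Lambda$ with $e(M)=c$ has a surjection $\Lambda^c\to M$. Its kernel is maximal CM of multiplicity at most $c\,e(\Lambda)$. So $M=\Coker\Phi$ for some $\Phi$ in the $R$-module $H=\Hom_\Lambda(\Lambda^{ce(\Lambda)},\Lambda^c)$. Let
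\[C_n=\bigl\{\Phi\in H\bigm|\ell\bigl(\Coker\Phi\otimes_RR/(z_1^n,\dots,z_d^n)\bigr)=n^dc\bigr\}.\]
These sets are constructible in the sense of \S\ref{compactness}. By Lech's limit formula \cite[Theorem 14.12]{Mat89}, a map $\Phi$ lies in all $C_n$ exactly when $\Coker\Phi$ is maximal CM of multiplicity $c$.

For each $M\in\CM\Lambda$ of multiplicity $c$, choose a system of parameters $\bx$ annihilating $\Ext^1_\Lambda(M,-)$. Let $D_M$ be the set of $\Phi$ for which there is no surjection $M\to\Coker\Phi\otimes_RR/(x_1^2,\dots,x_d^2)$. The existence of such a surjection is expressed by the solvability of matrix equations over a quotient of $\Lambda$ of finite length. So $D_M$ is constructible.

Suppose that $X=\Coker\Phi$ is maximal CM of multiplicity $c$. We claim that $\Phi\notin D_M$ if and only if $X\cong M$. One implication is obvious. For the other, put $Y=X/(x_1^2,\dots,x_{i-1}^2)X$ and consider a map $\varphi\colon M\to Y/x_i^2Y$. The obstruction in $\Ext^1_\Lambda(M,Y)$ to lifting its reduction $M\to Y/x_iY$ is $x_i$ times the obstruction to lifting $\varphi$. Hence it is zero. Applying this for $i=d,\dots,1$, we turn a surjection $M\to X/(x_1^2,\dots,x_d^2)X$ into a map $M\to X$ that agrees with it modulo $\bx$. This map is surjective by Nakayama's lemma. Its kernel is maximal CM of multiplicity zero, so it is an isomorphism.

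If there were infinitely many $M$ of multiplicity $c$, the countable family of all $C_n$ and all $D_M$ would have the finite intersection property. By Lemma~\ref{compact} it would have a common point $\Phi$. Taking $M=\Coker\Phi$ contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (1) implies (2) and (3). If $k$ is uncountable, (3) implies (2) by Lemma~\ref{countable}. Assume (2). We prove (1).

First let $d=2$. By Lemma~\ref{dim-two}(2), every indecomposable is $\tau$-periodic. Thus every component of $\CM\Lambda$ is finite, by Proposition~\ref{no-tube}. Take $W$ as in Lemma~\ref{dim-two}(3). Let $M$ be the direct sum of all modules in the components that contain a summand of $\Omega W$.

Let $X$ be an indecomposable which is not a summand of $M$. By repeated use of left almost split morphisms, any map $\Omega W\to X$ factors through arbitrarily long compositions of radical morphisms between direct sums of summands of $M$. The endomorphism ring of $M$ modulo injectives is artinian. Hence the map factors through an injective, and so it extends to the projective cover of $W$. This shows that $\Ext^1_\Lambda(W,X)=0$, and $X$ is injective by Lemma~\ref{dim-two}(3). So there are only finitely many indecomposables.

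Now let $d\ne2$, so that $\Lambda$ is Gorenstein. By Proposition~\ref{growth} we have $\beta_n=O(n)$, which excludes (d). The factorization argument just used, and its dual, show that there are no nonzero morphisms in $\cT$ between a finite component and any other component. Hence $\cT=\cT_0\times\cT_1$, where $\cT_0$ and $\cT_1$ are the additive closures of the finite and of the infinite components. Both are stable under $\Sigma^{\pm1}$. Write $G=G_0\oplus G_1$ accordingly.

Every indecomposable receives a nonzero morphism from $G$, by Lemma~\ref{test}. If $G_1=0$, every indecomposable therefore lies in one of finitely many finite components, and (1) holds. Suppose that $G_1\ne0$. We claim that there is a nonzero $Z\in\cT_1$ such that
\begin{equation}\label{bounded}
\lambda(\Sigma^nZ)\text{ is bounded on some infinite set of integers }n.
\end{equation}
In case (c), take $Z=G_1$.

In case (b), suppose first that the Yoneda algebra is left noetherian, its product being composition. Take $f$ as in Lemma~\ref{thin}, and let $K$ be the cone of the induced morphism $G\to\Sigma^mG$. The long exact sequence obtained from $\Hom_\cT(G,-)$ gives
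\[\sum_{i=0}^n\lambda(\Sigma^iK)=O(n).\]
So $K$ satisfies \eqref{bounded}. If the Yoneda algebra is right noetherian, apply Lemma~\ref{thin} to its opposite. Then $\sum_{i=0}^nh(K,\Sigma^iG)=O(n)$, and $K$ satisfies \eqref{bounded} by \eqref{serre}. In either case, if the component of $K$ in $\cT_1$ is nonzero, take it as $Z$. Otherwise $f$ induces an isomorphism $G_1\cong\Sigma^mG_1$, and we take $Z=G_1$. This proves the claim.

We may replace $Z$ by an indecomposable summand. By \eqref{bounded} and Lemma~\ref{test}, it is $\Sigma$-periodic. It is also $\nu$-periodic, because $\nu$ preserves $\lambda$. Since $\nu$ commutes with $\Sigma$, the object $Z$ is $\tau$-periodic. But $Z$ lies in an infinite component, contrary to Proposition~\ref{no-tube}. Hence $G_1=0$, and (1) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{commutative}]
We may assume that $R$ is Gorenstein and that (d) fails. The Betti numbers of $k$ are then polynomially bounded, so $R$ is a complete intersection by a theorem of Gulliksen; see \cite[Theorem 8.1.2]{Avr98}. For a complete intersection, $\Ext^*_R(k,k)$ is a finite module over the central polynomial algebra of cohomology operators; see \cite[\S 9.1]{Avr98}. Thus (b) holds.
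\end{proof}

\appendix
\section{Constructible sets in arbitrary characteristic}

This appendix supplies the dimension theory, compactness and specialization used above. Witt coordinates, as in Greenberg \cite{Gre61}, allow us to treat equal and mixed characteristic together.

\subsection{Coordinates}\label{coordinates}

Let $\cO=k$ if $k$ has characteristic zero, and let $\cO=W(k)$ be the ring of Witt vectors if $k$ has characteristic $p>0$. By Cohen's theorem, $R$ is an $\cO$-algebra with the same residue field. An $R$-module $V$ of finite length is, over $\cO$, a finite direct sum of copies of $k$ or of rings $W_j(k)$. A choice of decomposition identifies $V$ with the affine space $k^{\ell V}$.

In these coordinates, $\cO$-linear and $\cO$-bilinear maps are given by polynomials. A submodule of length $j$ is the injective image of $k^j$ under a polynomial map, so it is constructible of dimension $j$. By constructibility of fibre dimension, the lengths of the kernel and cokernel of a linear map are constructible functions of any coordinates on which the map depends polynomially. More generally, by Chevalley's theorem, every first-order condition on finitely many coordinates defines a constructible set.

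\subsection{Compactness}\label{compactness}

Let $H$ be a finitely generated $R$-module. Call a subset of $H$ \emph{constructible} if it is the inverse image of a constructible subset of $H/\mm^nH$ for some $n$.

\begin{lemma}\label{compact}
If $k$ is uncountable, every countable family of constructible subsets of $H$ with the finite intersection property has a common point.
\end{lemma}

\begin{proof}
Since $H$ is complete, a point of $H$ is a compatible sequence of points of the affine spaces $H/\mm^nH$. Compatibility and membership in the given sets are countably many first-order conditions, in countably many variables and with countably many parameters from $k$. Any finitely many of them can be satisfied. An uncountable algebraically closed field is $\aleph_1$-saturated, so all of them can be satisfied at once.
\end{proof}

\subsection{Specialization of a generic fibre}

\begin{proposition}\label{specialize}
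Let $\widehat N$ be a finitely generated $\Lambda[[t]]$-module annihilated by a power of $\mm$, and let $M_1,\dots,M_q$ be finitely generated $\Lambda$-modules. There is a $\Lambda$-module $N$ of finite length such that
\[\ell\Hom_\Lambda(M_i,\widehat N/t^n\widehat N)=n\,\ell\Hom_\Lambda(M_i,N)+O(1)\qquad(1\le i\le q).\]
\end{proposition}

\begin{proof}
A presentation of $M_i$ gives a natural exact sequence
\[0\to\Hom_\Lambda(M_i,V)\to V^{a_i}\to V^{b_i}\to Q_i(V)\to0.\]
Put $Q_0(V)=V$. It suffices to find $N$ with $\ell Q_i(\widehat N/t^n\widehat N)=n\,\ell Q_i(N)+O(1)$ for $0\le i\le q$. The functors $Q_i$ are right exact and commute with base change.

Choose $s\ge1$ with $\mm^s\widehat N=0$, and put $\overline\Lambda=\Lambda/\mm^s\Lambda$. For an algebraically closed field $L\supseteq k$, let $B(L)=L$ in characteristic zero and $B(L)=W_s(L)$ in characteristic $p$. Write $B=B(k)$. Then $\overline\Lambda$ is finite over $B$, and each $Q_i(\widehat N)$ is finite over the one-dimensional ring $B[[t]]$. Hence
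\[\ell Q_i(\widehat N/t^n\widehat N)=\ell\bigl(Q_i(\widehat N)/t^nQ_i(\widehat N)\bigr)=nc_i+O(1),\]
where $c_i$ is the length of $Q_i(\widehat N)[t^{-1}]$ over the artinian local ring $B((t))$.

Let $L$ be an algebraic closure of $k((t))$. There is a $B$-algebra homomorphism $B((t))\to B(L)$. In characteristic zero it is the inclusion. In characteristic $p$, send $t$ to its Teichm\"uller representative. This defines a map from $B[[t]]$ to $W_s(k[[t]])=\varprojlim_jW_s(k[t]/(t^j))$, and the image of $t$ is invertible in $W_s(L)$. Base change along $B((t))\to B(L)$ preserves length. Indeed, either both rings are fields, or both are local rings of length $s$ with maximal ideal generated by $p$.

Thus $N_L=\widehat N\otimes_{B[[t]]}B(L)$ is a finitely generated module over $\overline\Lambda\otimes_BB(L)$, and $Q_i(N_L)$ has length $c_i$ over $B(L)$. Choose generators $u_j$ of $\overline\Lambda$ over $B$. Then $N_L$ is the cokernel of a matrix $\sum_ju_j\otimes\Phi_j$, where the $\Phi_j$ are matrices over $B(L)$.

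Over $B(L)$, each $Q_i(N_L)$ is presented by a matrix whose entries are fixed $B$-affine functions of the entries of the $\Phi_j$. Its length is determined by the Smith normal form of that matrix, for which there are finitely many possibilities. So the requirement that these lengths be $c_0,\dots,c_q$ is a first-order condition, with parameters in $k$, on the coordinates of the $\Phi_j$. It has a solution in $L$. Since $k$ is algebraically closed, it has a solution in $k$. The cokernel of the corresponding matrix over $\overline\Lambda$ is the required module $N$.
\end{proof}

\end{document}
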